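\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Qpbar}{\overline{\mathbf Q}_p}
\newcommand{\mO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\hot}{\widehat{\otimes}}
\newcommand{\tri}{\mathrm{tri}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
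\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\slope}{sl}

\title{Potential overconvergence of trianguline representations\\ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a trianguline $n$-dimensional Galois representation of a CM field lies on an eigenvariety for $\GL_n$ after a finite base change, provided that its parameters are regular and non-ordinary with weights in $\Z_p$ and that its reduction satisfies the usual Taylor--Wiles hypotheses. This is a potential form of a conjecture of Hansen. The representation is not assumed to be self-dual, de Rham or residually automorphic. The main new input is local: any two components of the trianguline variety containing such parameters merge over a finite extension of the $p$-adic field. We prove this with the Fargues--Fontaine curve and combine it with a finite slope automorphy lifting theorem in positive defect.
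\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the question of which $p$-adic Galois representations come from overconvergent automorphic forms of finite slope. Hansen conjectured that an irreducible, odd, almost everywhere unramified representation appears on an eigenvariety for $\GL_n$ exactly when it is \textit{trianguline} at $p$, and that every triangulation gives a point \cite[Conjectures 1.2.3, 1.2.4]{Han}. Over CM fields, McDonald \cite{McD} proved in many cases that the condition is necessary. We prove that it is sufficient after a finite base change, for a large class of representations in every dimension.

We begin with some terminology; see \S\ref{ss:notation} and \S\ref{ss:oc} for details. Let $K/\Q_p$ be a finite extension and let $\delta=(\delta_1,\dots,\delta_n)$ be the parameter of a triangulation of a representation $r$ of $\Gal_K$. We call $\delta$ \textit{accessible} if
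\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item it is \textit{very regular}, that is, regular over every finite extension of $K$;
\item it is \textit{non-ordinary}, that is, $v_p((\delta_1\cdots\delta_k)(p))>0$ for all $0<k<n$;
\item all its weights lie in $\Z_p$.
\end{enumerate}
Condition (b) is automatic if $r$ is irreducible. Condition (c) is automatic if $K=\Q_p$ and $\delta$ is $\Q_p$-valued. Let $F$ be an imaginary CM field, $\rho$ an $n$-dimensional representation of $\Gal_F$, and $\delta=(\delta_v)_{v\mid p}$ a collection of parameters. We say that $(\rho,\delta)$ is \textit{overconvergent} if it is attached to a point of Hansen's eigenvariety for $\GL_n/F$ of some tame level. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $F$ be an imaginary CM field, let $p>n\ge2$, and let $\rho:\Gal_F\to\GL_n(\Qpbar)$ be continuous and almost everywhere unramified. Suppose that:
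\begin{enumerate}[label=(\roman*)]
\item $\ol\rho$ is absolutely irreducible and decomposed generic, $\ol\rho(\Gal_{F(\zeta_p)})$ is enormous, and $\ol\rho(\sigma)$ is scalar for some $\sigma\in\Gal_F\setminus\Gal_{F(\zeta_p)}$;
\item for each $v\mid p$, the representation $\rho_v:=\rho|_{\Gal_{F_v}}$ is trianguline of an accessible parameter $\delta_v$.
\end{enumerate}
Then there is a finite Galois CM extension $F'/F$, linearly disjoint from any given finite extension of $F$, such that $(\rho|_{\Gal_{F'}},\delta\circ\Nm_{F'/F})$ is overconvergent.

In place of (ii) it suffices that each $(\rho_v,\delta_v)$ lie on an irreducible component of the trianguline variety which contains some triangulated representation with accessible parameter.
\end{theorem}

The conditions in (i) are those of the automorphy lifting theorems of \cite{ACC}. The last sentence of the theorem covers all points of the components in question, whatever their weights. In particular it covers companion points, where $\delta_v$ is not the parameter of a triangulation.

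As one consequence, we obtain potential functoriality for forms which need not lie in any family with dense classical points.

\begin{corollary}\label{cor:sym}
Let $F$ be an imaginary quadratic field, let $m\ge1$, and let $p>2m+3$ be unramified in $F$. Let $\rho:\Gal_F\to\GL_2(\Qpbar)$ be continuous and almost everywhere unramified, with $\ol\rho(\Gal_F)\supset\SL_2(\mathbf F_p)$. Suppose that for each $v\mid p$ the representation $\rho_v$ is irreducible and trianguline with Sen weights in $\Z_p$, and that at some embedding of $F_v$ the two weights differ by an irrational number. Then $\operatorname{Sym}^m\rho$ is overconvergent over a finite CM extension of $F$.
\end{corollary}

\subsection{History}

For $\GL_2/\Q$, Kisin \cite{Kis03} found the crystalline period of a finite slope eigenform and asked whether such periods characterize the eigencurve. Emerton \cite{Eme} proved this under mild hypotheses, using the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$. For definite unitary groups, Breuil--Hellmann--Schraen \cite{BHS} showed that a patched eigenvariety is a union of irreducible components of the trianguline variety, up to auxiliary factors. They conjectured that the components containing a crystalline point all occur, and related this to automorphy lifting in arbitrary regular weight. Bellovin \cite{Bel} proved modularity results for two-dimensional trianguline representations of totally real fields by patching extended eigenvarieties.

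In these settings classical points are Zariski dense. For $\GL_n$ over an imaginary CM field they are expected to be rare \cite{CM}, although trianguline representations exist in abundance \cite{FKP}. McDonald's theorem \cite{McD} gets around this by embedding the eigenvariety into that of a unitary group. This does not directly give the converse, since it is not clear that a point of the unitary eigenvariety with reducible Galois representation comes from the boundary.

\subsection{Proof method}

A patching argument can only transport automorphy along an irreducible component of the trianguline variety $X_\tri$, and these components are poorly understood. Without self-duality there is also no supply of classical forms with prescribed local behaviour. We proceed in three steps:
\begin{enumerate}[itemsep=0pt]
\item Show that any two components with accessible points merge after a finite base change.
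\item Show that a component which meets an automorphic crystalline component in small slope consists of overconvergent points.
\item Find, after base change, a non-ordinary classical form to which Step 2 applies.
\end{enumerate}

Step 1 is the following local statement. It holds for every $p$ and $n$, and places no bound on the slopes.

\begin{theorem}\label{thm:local}
Let $r,r':\Gal_K\to\GL_n(\Qpbar)$ be trianguline of accessible parameters $\delta,\delta'$. Then there is a finite extension $K'/K$ such that the restrictions of $(r,\delta)$ and $(r',\delta')$ to $K'$ are residually trivial and lie on the same irreducible component of the trianguline variety for $K'$.
\end{theorem}

If we forget the Galois action, a triangulation becomes a flag in the trivial bundle on the Fargues--Fontaine curve. We join any two non-ordinary flags by an explicit family, in which the slopes vary continuously. We then describe the family by its polar parts at $t=0$ and perturb these until they are algebraic, which is possible because $\Qpbar$ is dense in $B_{\mathrm{dR}}^+$. The perturbed family carries an action of an open subgroup of $\Gal_K$, and it is still trivial as a family of bundles. It is therefore a family of trianguline representations.

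Step 2 is an automorphy lifting theorem whose conclusion involves no base change (see Theorem \ref{thm:lifting} for the hypotheses away from $p$).

\begin{theorem}\label{thm:liftintro}
Let $\rho$ be congruent to $r_\iota(\pi)$, with $\pi$ cuspidal of weight $0$. Suppose that each $(\rho_v,\delta_v)$ lies on a component of $X_\tri$ containing a regular crystalline point of small slope which connects to $r_\iota(\pi)_v$. Then $(\rho,\delta)$ is overconvergent.
\end{theorem}

To prove it we patch overconvergent homology. We do not assume that mod $p$ cohomology vanishes outside the Borel--Wallach range, and we make no attempt to describe the whole patched eigenvariety. Instead we follow one Euler characteristic. It is non-zero in weight $0$ by the method of \cite{CG,ACC}, and Serre's theorem on Koszul homology then produces a component of full dimension. The points of classical weight on this component are crystalline and Zariski dense, which identifies it with a component of $X_\tri$.

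For Step 3 we change one local condition in Qian's potential automorphy theorem \cite{Qia}, so that the Dwork motive is close at $p$ to the Fermat fibre. Fontaine--Laffaille theory then provides points of arbitrarily small slope on a single component.

\subsection{Related work}

Calegari--Geraghty patching \cite{CG} was made unconditional over CM fields in \cite{ACC}, and was carried out for completed homology by Gee--Newton \cite{GN}. Hansen--Thorne \cite{HT} compare the eigenvariety of $\GL_n/\Q$ with a trianguline deformation ring near a classical point, under various hypotheses. For $n=2$, the compatibility of completed cohomology with the $p$-adic Langlands correspondence is studied in \cite{Iva}. We rely on local-global compatibility at $p$ for torsion classes, due to Caraiani--Newton \cite{CN} and Hevesi \cite{Hev} (see also \cite{AHTW}), and on the generic reducedness theorem of \cite{BCGNT}. The use of a non-ordinary Fermat fibre also goes back to \cite{BCGNT}, in the symplectic case.

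The model for Theorem \ref{thm:local} is the connectedness of the non-ordinary locus in two-dimensional Barsotti--Tate deformation spaces, due to Kisin and Gee \cite{Kis09,Gee}. Bartlett--Le Hung--Levin \cite{BLL} recently used ramified base change to control crystalline components for $n=3$ in minimal regular weight. Those proofs use integral $p$-adic Hodge theory, which plays no part in ours. Our coordinates on flags are an analogue of the coordinates on zastava spaces in \cite{FKMM}, and the density of $\Qpbar$ in $B_{\mathrm{dR}}^+$ is a theorem of Colmez \cite{Col}.

\subsection{What is and is not proved}

As far as we know, Theorem \ref{thm:main} is the first result placing general non-geometric trianguline representations on eigenvarieties in arbitrary dimension without self-duality. It falls short of Hansen's conjecture: besides the residual hypotheses, it needs a base change, and it says nothing about components without accessible points. We discuss these restrictions in \S\ref{ss:final}.

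\subsection{Contents}

Section \ref{s:flags} connects flags on the Fargues--Fontaine curve. Section \ref{s:components} restores the Galois action and proves Theorem \ref{thm:local}. Section \ref{s:patching} constructs the patched eigenvariety and proves Theorem \ref{thm:liftintro}. Section \ref{s:seed} produces the non-ordinary classical form, and Section \ref{s:main} deduces Theorem \ref{thm:main}.

\subsection{Notation and conventions}\label{ss:notation}

Coefficients lie in a finite extension $E/\Q_p$ with ring of integers $\mO$ and uniformizer $\varpi$. We enlarge $E$ without comment, and irreducible components are always geometric. We normalize $v_p(p)=1$ and fix $\iota:\Qpbar\simeq\mathbf C$.

Let $K/\Q_p$ have degree $d$. The Artin map sends uniformizers to geometric Frobenius elements, and $\eps$ is the cyclotomic character. For $k\in\Z^{\Hom(K,E)}$ we write $x^k=\prod_\tau\tau(x)^{k_\tau}$. Weights are normalized by $\wt_\tau(x^k)=-k_\tau$, so that $\eps$ has weight $-1$. For a character $\eta$ of $K^\times$ we put $\mu(\eta)=v_p(\eta(p))/d$, which is unchanged by composition with a norm. The \textit{slopes} of a parameter are $\mu_k(\delta)=\mu(\delta_1\cdots\delta_k)$ for $0<k<n$.

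A parameter is \textit{regular} if no $\delta_i/\delta_j$ with $i\ne j$ is of the form $x^{-k}$ or $\eps x^k$ with $k\ge0$. It is \textit{very regular} if this remains true after multiplying by any character of finite order. Note that an excluded ratio $\eta$ has integral weights and satisfies
\begin{equation}\label{eq:irregular}
|\mu(\eta)|\ \ge\ \frac1d\sum_\tau|\wt_\tau(\eta)|-1 .
\end{equation}

A \textit{pair} $(r,\delta)$ is a representation $r:\Gal_K\to\GL_n(E)$ which is trianguline of parameter $\delta$. Let $X^\square(\ol r)$ be the rigid framed deformation space of $\ol r$, and let $\mc T_K^n$ be the space of characters of $(K^\times)^n$. The regular pairs form a subset $U_\tri(\ol r)\subset X^\square(\ol r)\times\mc T_K^n$, whose Zariski closure is $X_\tri(\ol r)$. By \cite[Th\'eor\`eme 2.6]{BHS}, $X_\tri(\ol r)$ is equidimensional of dimension $n^2+dn(n+1)/2$, and $U_\tri(\ol r)$ is Zariski open in it and smooth over $\mc T_K^n$.

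A crystalline representation has \textit{weight $0$} if its Hodge--Tate weights are $0,\dots,n-1$ at every embedding. We write $r\sim r'$, and say that $r$ \textit{connects} to $r'$, if they lie on a common irreducible component of a crystalline lifting ring. The generic fibres of these rings are regular \cite{Kis08}, so this is an equivalence relation. See \cite[\S1.4]{BLGGT} for its formal properties.

Finally, let $r$ be crystalline with weights $h_{\tau,1}<\dots<h_{\tau,n}$ and distinct Frobenius eigenvalues $\varphi_1,\dots,\varphi_n$, and put $\delta_j=\operatorname{unr}(\varphi_j)x^{-h_j}$. Weak admissibility shows that
\begin{equation}\label{eq:noncritical}
\mu_k(\delta)<1/d\ \text{ for all }k\quad\Longrightarrow\quad r\text{ is trianguline of parameter }\delta,
\end{equation}
because a critical refinement would raise the Hodge number of some step by at least $1/d$.

\section{Flags on the Fargues--Fontaine curve}\label{s:flags}

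In this section there is no Galois action. The result we need later is Proposition \ref{prop:flags}.

\subsection{Bundles with coefficients}

We view the curve as an annulus glued along its two boundary circles. Let $v$ be the valuation of $\mathbf C_p^\flat$ with $v(p^\flat)=1$. For $\varrho>0$ consider the valuation
\[
v_\varrho\Big(\sum[x_i]p^i\Big)=\min_i\,(\varrho\,v(x_i)+i)
\]
on $W(\mO_{\mathbf C_p^\flat})[1/p[p^\flat]]$. Fix a rational number $\varrho_0\in(1/p,1)$. Let $B$ be the completion for the $v_\varrho$ with $\varrho\in[\varrho_0,p\varrho_0]$, and let $B'$ be the completion for $v_{\varrho_0}$. There are two maps $B\to B'$, the inclusion and $\varphi$. A point of the Berkovich spectrum of $B$ has a \textit{radius} $\varrho$, at which each $[x]$ has valuation $\varrho\,v(x)$. We use the following facts.
\begin{enumerate}[label=(B\arabic*),itemsep=0pt]
\item $B$ is a principal ideal domain. Its residue fields at maximal ideals are algebraically closed complete fields with the same value group and residue field as $\mathbf C_p$.
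\item Fontaine's element $t$ is a unit in $B'$, and $B/t^N=B_{\mathrm{dR}}^+/t^N$ as Banach algebras.
\item The sequence $0\to\Q_p\to B\xrightarrow{\varphi-1}B'\to0$ is exact.
\item $\Qpbar$ is dense in $B_{\mathrm{dR}}^+/t^N$.
\end{enumerate}
The first three are in \cite{FF}, and the last is in \cite{Col}.

For an affinoid $E$-algebra $A$ put $B_A=B\hot_{\Q_p}A$ and $B'_A=B'\hot_{\Q_p}A$. The sequence in (B3) splits as a sequence of Banach spaces, so it stays exact after $\hot A$. A \textit{bundle over $A$} is a finite free $B_A$-module $M$ with a $\varphi$-semilinear map $\varphi:M\to M\otimes_{B_A}B'_A$ whose matrix is invertible. It is \textit{trivial} if it has a $\varphi$-invariant basis. In that case $M^{\varphi=1}$ is the free $A$-module on this basis. The ring $B_E$ is a finite product of Dedekind domains permuted transitively by $\varphi$, so a non-zero $\varphi$-eigenvector in $B_E$ is not a zero divisor.

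\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item If $\alpha\in A$ has $|\alpha|>1$ at every point, then $1-\alpha\varphi:B_A\to B'_A$ has a continuous $A$-linear right inverse.
\item The matrices in $\GL_n(B'_A)$ which define trivial bundles form an open set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Separating the terms $[x]p^i$ with $v(x)\ge1$ from those with $v(x)<1$, we write $f\in B'$ as $f^++f^-$. Doing so on an orthonormal basis makes the decomposition bounded and linear. From the formula for $v_\varrho$, the element $\varphi^mf^+$ lies in $B$ and has norm $O(p^{-\varrho_0p^m}\|f\|)$ for $m\ge0$. Likewise $\varphi^{-m}f^-$ lies in $B$ and has norm $O(\|f\|)$ for $m\ge1$. A right inverse is given by
\[
f\longmapsto\sum_{m\ge0}\alpha^m\varphi^mf^+-\sum_{m\ge1}\alpha^{-m}\varphi^{-m}f^- .
\]

(2) After a change of basis we must trivialize a matrix $1+Z$ with $Z$ small. By (B3) there is $W$ with $W-\varphi W=Z$ and $\|W\|=O(\|Z\|)$. Changing basis by $1+W$ replaces $Z$ by a matrix of norm $O(\|Z\|^2)$, and we iterate.
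\end{proof}

\begin{definition}
A \textit{flag over $A$} is a filtration $0=\mc F_0\subset\dots\subset\mc F_n=B_A^n$ by $\varphi$-stable direct summands, together with \textit{eigenvalues} $\alpha_1,\dots,\alpha_n\in A^\times$ of product $1$, such that $\mc F_j/\mc F_{j-1}$ is free on a vector on which $\varphi$ acts by $\alpha_j$. We put $a_k=\alpha_1\cdots\alpha_k$. The flag is \textit{non-ordinary} if $|a_k|<1$ everywhere for $0<k<n$.
\end{definition}

\begin{proposition}\label{prop:flags}
Let $\mc F^0,\mc F^1$ be non-ordinary flags over $E$. There are a connected reduced affinoid $Y=\Sp A$, distinct points $s_0,s_1\in Y(E)$, and a flag over $A$ whose fibre at $s_i$ is a $\GL_n(E)$-translate of $\mc F^i$, with the same eigenvalues. On $Y$, each $v_p(a_k)$ stays between its values at $s_0$ and $s_1$.
\end{proposition}

\subsection{Coordinates}

Let $e_1,\dots,e_n$ be the standard basis of $B_A^n$. Given a flag, choose a generator $P_k$ of $\bigwedge^k\mc F_k$ with $\varphi P_k=a_kP_k$. Let $Q_k$ be the coefficient of $e_1\wedge\dots\wedge e_k$ in $P_k$. For $j>k$ let $R_{j,k}$ be the coefficient of $e_1\wedge\dots\wedge e_{k-1}\wedge e_j$, and put $R_k=R_{k+1,k}$. All of these lie in $B_A^{\varphi=a_k}$, and the Pl\"ucker relations give
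\begin{equation}\label{eq:plucker}
R_{j,k}\,Q_{k+1}\equiv R_{j,k+1}\,R_k\pmod{Q_k}\qquad(j>k+1).
\end{equation}
We call $(a_k,Q_k,R_k)_{0<k<n}$ the \textit{coordinates} of the flag.

Conversely, a collection of elements $a_k\in A^\times$ and $Q_k,R_k\in B_A^{\varphi=a_k}$ is a \textit{coprime system} if no $Q_k$ is a zero divisor in $B_A$ or $B'_A$, and if each of the pairs $(Q_k,R_k)$ and $(Q_k,Q_l)$, $k\neq l$, generates the unit ideal of $B_A$.

\begin{lemma}\label{lem:coordinates}
Every coprime system over $A$ is the system of coordinates of a flag. Suppose that at finitely many $E$-points it specializes to coprime systems which are the coordinates of given flags. Then the flag over $A$ can be chosen to specialize to these flags.
\end{lemma}

\begin{proof}
We first construct $R_{j,k}\in B_A^{\varphi=a_k}$ satisfying \eqref{eq:plucker}, by descending induction on $k$. As $Q_{k+1}$ is invertible modulo $Q_k$, the congruence has a solution $R\in B_A$. Applying $\varphi$ to it shows that $\varphi R-a_kR=a_kQ_kz$ for some $z\in B'_A$. By (B3) there is $y\in B_A$ with $y-\varphi y=z$, and we take $R_{j,k}=R+Q_ky$. Any two solutions differ by an element of $AQ_k$. The same holds in the given fibres, so we can match the prescribed values there.

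In the total ring of fractions, put
\[
c_k=e_k+\sum_{j>k}\frac{R_{j,k}}{Q_k}e_j\quad(k<n),\qquad c_n=e_n,\qquad P_k=Q_k\,c_1\wedge\dots\wedge c_k .
\]
Localize at a maximal ideal of $B_A$. There is an index $m$ such that $Q_k$ is a unit for all $k\ne m$. The vectors $c_k$ with $k\neq m$ are then integral, and so is $c'_m=c_m-(R_m/Q_m)c_{m+1}$, by \eqref{eq:plucker}. Together they form a basis. For $k\ne m$, the vector $P_k$ is a unit times the wedge product of the first $k$ basis vectors, while
\[
P_m=c_1\wedge\dots\wedge c_{m-1}\wedge(Q_mc'_m+R_mc_{m+1}).
\]
This is unimodular because $Q_m$ and $R_m$ are coprime. So the $P_k$ are the Pl\"ucker vectors of a filtration by direct summands.

Applying $\varphi$ to the identity $Q_1\cdots Q_{k-1}P_k=Q_1c_1\wedge\dots\wedge Q_kc_k$ gives $\varphi P_k=a_kP_k$. Hence the filtration is a flag with eigenvalues $a_k/a_{k-1}$, where $a_0=a_n=1$. At one of the given points, both its fibre and the given flag are generically spanned by the $c_k$, so they agree.
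\end{proof}

\begin{lemma}\label{lem:general}
Every flag over $E$ has a $\GL_n(E)$-translate whose coordinates form a coprime system with all $R_k\neq0$.
\end{lemma}

\begin{proof}
On the flag variety, $Q_k$ and $R_k$ cut out distinct irreducible divisors, and so do $Q_k$ and $Q_l$. Let $I\subset\GL_{n,B_E}$ be the closed subscheme where one of these pairs vanishes on the translated flag. Its fibres over $\Spec B_E$ have codimension at least $2$, so $\dim I\le n^2-1$.

Choose the $n^2$ entries of $g$ in $E$ one at a time. At each stage, all but finitely many choices define a hyperplane which contains no irreducible component of what remains of $I$, and on which the polynomial $\det\cdot\prod_kQ_kR_k$ stays non-zero over each generic point of $\Spec B_E$. Each step lowers the dimension of what remains of $I$, so at the end nothing remains.
\end{proof}

\subsection{Joining coprime systems}

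\begin{lemma}\label{lem:avoid}
Let $Y_0=\Sp A_0$ be a closed disc or annulus with two marked $E$-points. Let $P\in B_E$ be a non-zero-divisor, and let $Q\in B_{A_0}$ be coprime to $P$ at the marked points. Then $P$ and $Q$ are coprime over a connected affinoid subdomain of $Y_0$ containing the marked points.
\end{lemma}

\begin{proof}
The ring $B_E/P$ is Artinian. Let $C$ be one of its residue fields. The image of $Q$ is a non-zero analytic function on $(Y_0)_C$, so it has finitely many zeros, and none of them is a marked point. By (B1), each zero lies in an open disc with algebraic centre and radius in $p^\Q$ which misses the marked points. Remove from $Y_0$ these finitely many discs and their conjugates over $E$, for every $C$. The result is a connected affinoid $\Sp A$. The image of $Q$ in each $C\hot_EA$ is a unit, and so $Q$ is a unit in $B_A/P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flags}]
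By Lemma \ref{lem:general} we may assume that the coordinates $(a_k^i,Q_k^i,R_k^i)$ of $\mc F^i$ form a coprime system with $R^i_k\ne0$. By Lemma \ref{lem:coordinates} it suffices to join the two systems by a coprime system.

For $x\in\mathbf C_p^\flat$ with $0<v(x)<\infty$, and for $0<|a|<1$, the series
\[
f_x(a)=\sum_{m\in\Z}a^{-m}[x^{p^m}]
\]
converges, is analytic in $a$, and satisfies $\varphi f_x(a)=af_x(a)$. At a point of radius $\varrho$ its $m$-th term has valuation $p^m\varrho\,v(x)-m\,v_p(a)$, which is strictly convex in $m$. So a single term dominates unless the class of $\varrho$ in $\R_{>0}/p^\Z$ equals
\[
\gamma(x,a)=\frac{v_p(a)}{(p-1)\,v(x)} .
\]
Thus all zeros of $f_x(a)$ have radius in the class $\gamma(x,a)$.

Choose elements $x_k,x'_k$ for $0<k<n$ such that the $2(n-1)$ sets
\[
\{\gamma(x_k,a^0_k),\gamma(x_k,a^1_k)\},\qquad\{\gamma(x'_k,a^0_k),\gamma(x'_k,a^1_k)\}
\]
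are pairwise disjoint and avoid the radii of the zeros of all $Q_l^i$ and $R_l^i$. This is possible because $\Q_{>0}/p^\Z$ is infinite. Then $f_{x_k}(a)$ and $f_{x'_k}(a)$ have no common zero for any $a$. We pass from the first system to the second by the following moves.
\begin{enumerate}[itemsep=0pt]
\item For each $k$ in turn, replace $Q^0_k$ by $f_{x_k}(a_k^0)$ along the pencil $(1-s)Q_k^0+sf_{x_k}(a^0_k)$, $|s|\le1$. Then replace each $R^0_k$ by $f_{x'_k}(a_k^0)$ in the same way.
\item For each $k$ in turn, move the triple $(a,f_{x_k}(a),f_{x'_k}(a))$ from $a=a_k^0$ to $a=a_k^1$, over the smallest closed annulus centred at $0$ that contains both.
\item Perform the moves of type 1 for the second system, in reverse.
\end{enumerate}
In each move we need one varying element to be coprime to one fixed element, and this holds at both ends. The fixed element is $R_k\prod_{l\ne k}Q_l$ or $Q_k$ for type 1, and $\prod_{l\neq k}Q_l$ for type 2. By Lemma \ref{lem:avoid}, coprimality holds over a connected affinoid containing both ends.

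Glue these affinoids end to end. This gives a connected reduced affinoid curve $Y=\Sp A$, over which the $a_k,Q_k,R_k$ glue. Each $Q_k$ is non-zero in all but finitely many fibres, so it is not a zero divisor. We have obtained the required coprime system.
\end{proof}

\section{Components of the trianguline variety}\label{s:components}

We now prove Theorem \ref{thm:local}. Fix $K/\Q_p$ of degree $d$.

\subsection{Restriction of components}

Let $Z$ be an irreducible component of $X_\tri(\ol r)$ and let $K'/K$ be finite. Since $U_\tri(\ol r)$ is smooth over $\mc T_K^n$, very regular pairs are Zariski dense in $Z$. Restriction to $K'$ sends them into the smooth open subset $U_\tri(\ol r|_{\Gal_{K'}})$. Hence $Z$ maps into a unique irreducible component $Z_{K'}$ of $X_\tri(\ol r|_{\Gal_{K'}})$, and $(Z_{K'})_{K''}=Z_{K''}$.

Let $x,x'$ be very regular pairs over finite extensions of $K$. We write $x\approx x'$ if their restrictions to some common finite extension are residually trivial and lie on the same component. This is an equivalence relation, and Theorem \ref{thm:local} says that all accessible pairs are equivalent.

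\begin{lemma}\label{lem:family}
Let $Y=\Sp A$ be a connected reduced affinoid. Let $r_A:\Gal_K\to\GL_n(A)$ and $\delta_A:(K^\times)^n\to A^\times$ be continuous, and suppose that every fibre is a very regular pair. Then all fibres are equivalent. Moreover, the class of a very regular pair is unchanged by conjugation and by twisting with an unramified Galois character.
\end{lemma}

\begin{proof}
On an open subgroup, $r_A$ takes values in $1+pM_n(A^\circ)$. We get a morphism from $Y$ to the smooth space $U_\tri(\mathbf 1)$, and its image lies in one connected component.

For conjugation by $g$, apply this to the pencil $1+s(g-1)$, $|s|\le1$, with small discs around the zeros of its determinant removed. For a twist by $\eta$, first restrict so that $\eta\equiv1\bmod p^2$, and then use the twists by $\eta^s$.
\end{proof}

\subsection{Restoring the Galois action}

Bundles over $E$ with a continuous semilinear action of $\Gal_K$ are equivalent to $(\varphi,\Gamma_K)$-modules over the Robba ring \cite{Ber}, \cite[Chapitre 10]{FF}. A representation $r$ corresponds to $B_E\otimes_Er$.

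For $b\in A^\times$ and a continuous character $\eta:\Gal_K\to A^\times$, let $L(b,\eta)=B_Ae$ with $\varphi e=be$ and $\sigma e=\eta(\sigma)e$. For $A=E$ this corresponds to the character $\eta(x)\,b^{v_p(\Nm_{K/\Q_p}x)}$, and every character has this form. The submodules attached to the characters $x\mapsto\tau(x)$ \cite[Notation 6.2.7]{KPX} therefore give pairwise coprime elements $t_\tau\in B_E$, with product $t$ up to a unit, such that
\[
\varphi t_\tau=\beta_\tau t_\tau,\qquad v_p(\beta_\tau)=1/d,\qquad\sigma t_\tau=\psi_\tau(\sigma)t_\tau .
\]
The character $\psi_\tau$ has weight $-1$ at $\tau$ and weight $0$ elsewhere.

Consider the following data over $A$:
\begin{itemize}[itemsep=0pt]
\item a non-empty set $\Sigma\subset\Hom(K,E)$, integers $h_{\tau,1}<\dots<h_{\tau,n}$ for $\tau\in\Sigma$, and an integer $N\ge\max_\tau(h_{\tau,n}-h_{\tau,1})$; we put $t_\Sigma=\prod_{\tau\in\Sigma}t_\tau$ and $t_j=\prod_{\tau\in\Sigma}t_\tau^{h_{\tau,j}}$;
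\item units $\alpha_j\in A^\times$; we put $b_j=\alpha_j\prod_{\tau\in\Sigma}\beta_\tau^{h_{\tau,j}}$;
\item $A^\times$-valued characters $\eta_j$ of an open subgroup of $\Gal_K$, and units $\omega_j$ of $B_A/t_\Sigma^N$ with $\eta_j(\sigma)\,\sigma(\omega_j)=\omega_j$.
\end{itemize}
Let $L=\bigoplus_jL(b_j,\eta_j)$, with basis $e_1,\dots,e_n$. For an upper triangular unipotent matrix $u$ over $B_A$, define the bundle
\[
M(u)=\bigoplus_jB_A\cdot t_j^{-1}ue_j\ \subset\ L[1/t].
\]
It is filtered, with graded pieces $t_j^{-1}L(b_j,\eta_j)$ of eigenvalue $\alpha_j$, and it depends only on $u$ modulo $t_\Sigma^N$.

We call $u$ \textit{algebraic} if $u_{ij}\equiv c_{ij}\,\omega_i/\omega_j\bmod t_\Sigma^N$ with $c_{ij}\in\Qpbar\otimes_{\Q_p}A$. In that case $\omega_jue_j\equiv\sum_ic_{ij}\omega_ie_i$ is fixed modulo $t_\Sigma^N$ by an open subgroup $\Gal_{K'}$, so $M(u)$ is stable under $\Gal_{K'}$. If $M(u)$ is also trivial, then $M(u)^{\varphi=1}$ is a continuous representation of $\Gal_{K'}$ over $A$. Its fibres are trianguline, with parameter the restriction to $K'$ of
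\begin{equation}\label{eq:parameter}
\delta_j(x)=\eta_j(x)\,b_j^{v_p(\Nm x)}\prod_{\tau\in\Sigma}\tau(x)^{-h_{\tau,j}},\qquad\text{so that}\quad\mu(\delta_j)=v_p(\alpha_j).
\end{equation}

\begin{proposition}\label{prop:descent}
Suppose that the $\alpha_j$ are the eigenvalues of a flag $\mc F$ over $A$, and that $v_p(b_1)<\dots<v_p(b_n)$ at every point. Then there is an algebraic $u$ such that $M(u)$ is trivial.

Suppose moreover that at distinct $E$-points $s_0,s_1$ the fibres of $\mc F$ are isomorphic, as filtered bundles, to $M(u^0)$ and $M(u^1)$ with $u^0,u^1$ algebraic. Then we can arrange that $u(s_i)$ is conjugate to $u^i$ by a diagonal matrix over $E$.
\end{proposition}

\begin{proof}
We prove the second statement; for the first, ignore the marked points. Let $\mf a\subset A$ be the ideal of $\{s_0,s_1\}$.

Choose a basis $g_1,\dots,g_n$ of $B_A^n$ adapted to $\mc F$, with $\varphi g_j\equiv\alpha_jg_j$ modulo $\mc F_{j-1}$. At $s_i$, the vectors $t_j^{-1}u^ie_j$ form another basis of this kind. The two bases differ by a triangular matrix with diagonal entries in $(B_E^{\varphi=1})^\times=E^\times$. After conjugating $u^i$ by a diagonal matrix, and changing $(g_j)$ by a unipotent matrix over $B_A$, we may assume that they agree.

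In the basis $(t_jg_j)$ the matrix of $\varphi$ is upper triangular over $B'_A$, with diagonal entries $b_j$. We look for a unipotent matrix $w$ over $B_A$ which makes it diagonal. For fixed $j$ and descending $l<j$, this means solving equations
\[
w_{lj}-(b_l/b_j)\,\varphi(w_{lj})=z_{lj},
\]
where $z_{lj}\in B'_A$ depends on the entries already found. At $s_i$ a solution is given by $(u^i)^{-1}$. Take any element with these values at $s_0$ and $s_1$. The error lies in $\mf aB'_A$, and since $|b_l/b_j|>1$, Lemma \ref{lem:basic}(1) corrects it by an element of $\mf aB_A$. Thus $u'=w^{-1}$ satisfies $u'(s_i)=u^i$, and $M(u')\simeq B_A^n$ is trivial.

It remains to make $u'$ algebraic. The element $u'_{lj}\omega_j/\omega_l$ of $B_A/t_\Sigma^N$ has algebraic values at $s_0$ and $s_1$. It is therefore the sum of an element of $\Qpbar\otimes A$ and an element of $\mf a(B_A/t^N_\Sigma)$. By (B2) and (B4), the image of $\Qpbar\otimes\mf a$ is dense in the latter space. By the open mapping theorem there are algebraic matrices $u\equiv u'\bmod\mf a$ arbitrarily close to $u'$. The matrix of $\varphi$ in the basis $(t_j^{-1}ue_j)$ depends continuously on $u$. So $M(u)$ is trivial for $u$ close enough to $u'$, by Lemma \ref{lem:basic}(2).
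\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $x^0,x^1$ be accessible pairs. Enlarging $K$, we may assume $d\ge2$. Let $\mu_{\max}$ be the largest of their slopes and put $c=2\mu_{\max}+1$. Call a system of integers $h=(h_{\tau,j})$ \textit{wide} if $h_{\tau,j+1}-h_{\tau,j}>dc$ for all $\tau\in\Hom(K,E)$ and all $j$. Call a pair over a finite extension of $K$ \textit{wide} if it is non-ordinary, its slopes are at most $\mu_{\max}$, and its weights are induced by a wide system.

If the slopes of $\delta$ lie in $[0,\mu_{\max}]$, then $|\mu(\delta_i/\delta_j)|\le c-1$. Suppose that in addition its weights are integers with gaps greater than $dc$ at all embeddings above one $\tau\in\Hom(K,E)$. Then $\delta$ is very regular, by \eqref{eq:irregular}. If $\Sigma$ contains those embeddings, we also have
\begin{equation}\label{eq:gap}
v_p(b_{j+1})-v_p(b_j)>1 .
\end{equation}

\textit{Step 1: we may assume that $x^0$ and $x^1$ are wide.} The map from $U_\tri$ to the affine space of weights is smooth, and wide systems are dense among systems of weights in $\Z_p$. So every neighbourhood of $x^i$ contains a wide pair with the same slopes.

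\textit{Step 2: a wide pair is equivalent to one of the form $M(u)^{\varphi=1}$}, where $\Sigma$ consists of all embeddings of a finite extension, $\eta_j=\omega_j=1$, $u$ is algebraic and $\prod_j\alpha_j=1$.

The weights increase along the triangulation, and $H^1(\Gal_K,t^kB_{\mathrm{dR}}^+)=0$ for $k>0$, so the representation is de Rham. After restriction it is semistable. By \eqref{eq:gap} its Frobenius slopes differ by more than $1$. Hence it is crystalline, and $D_{\mathrm{cris}}$ has a basis $e_j$ with $\varphi e_j=b_je_j$ for some $b_j\in E^\times$. The flag spanned by the $e_j$ corresponds to the triangulation. It is transverse to the Hodge filtration, since the weights increase. So for each $\tau$ the Hodge filtration is spanned by vectors $e_j+\sum_{l<j}c_{lj}e_l$ of degree $h_{\tau,j}$, with $c_{lj}$ algebraic.

The bundle of a crystalline representation is the modification of the bundle of $D_{\mathrm{cris}}$ by the lattice $\operatorname{Fil}^0(D_{\mathrm{dR}}\otimes B_{\mathrm{dR}})$. It is therefore $M(u)$ for any lift $u$ of $(c_{lj})$. Finally $\prod_j\alpha_j$ is a unit, and an unramified twist makes it $1$. The twist is harmless by Lemma \ref{lem:family}.

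\textit{Step 3: wide pairs with the same weights are equivalent.} Put both in the form of Step 2 over a common field. Proposition \ref{prop:flags} joins the underlying flags over a connected affinoid, with slopes in $(0,\mu_{\max}]$. By \eqref{eq:gap}, Proposition \ref{prop:descent} applies. It gives a family of very regular pairs whose fibres at $s_0$ and $s_1$ are conjugate to restrictions of the two given pairs. Now apply Lemma \ref{lem:family}.

\textit{Step 4: if wide systems $h,h'$ agree at one embedding $\tau$, then some wide pair of weights $h$ is equivalent to some wide pair of weights $h'$.} Take $A=E\langle s\rangle$, $\Sigma=\{\tau\}$, and the constant flag underlying a pair as in Step 2. For $\tau'\ne\tau$ the element $t_{\tau'}$ is a unit modulo $t_\tau^N$. By (B4) there is $c_{\tau'}\in\Qpbar\otimes E$ such that $c_{\tau'}t_{\tau'}$ is as close to $1$ as we like in $B_E/t_\tau^N$. With $m_{\tau',j}=(1-s)h_{\tau',j}+sh'_{\tau',j}$, we can then define
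\[
\omega_j=\prod_{\tau'\ne\tau}\exp\big(m_{\tau',j}\log(c_{\tau'}t_{\tau'})\big),\qquad
\eta_j=\prod_{\tau'\neq\tau}\exp\big(-m_{\tau',j}\log\psi_{\tau'}\big).
\]
These satisfy $\eta_j(\sigma)\sigma(\omega_j)=\omega_j$ on a small open subgroup fixing the $c_{\tau'}$. The first part of Proposition \ref{prop:descent} gives a family of pairs over the disc. All of them are very regular, because of their weights above $\tau$. By \eqref{eq:parameter}, the fibres at $s=0$ and $s=1$ have weights $h$ and $h'$. They are equivalent by Lemma \ref{lem:family}.

Since $d\ge2$, there is a wide system which agrees with the weights of $x^0$ at one embedding and with those of $x^1$ at another. Steps 3 and 4 now give $x^0\approx x^1$. \qed

\section{A patched eigenvariety in positive defect}\label{s:patching}

\subsection{Overconvergent homology}\label{ss:oc}

Let $F$ be an imaginary CM field. We use the locally symmetric spaces $X_K$ and the algebraic local systems $\mc V_\lambda$ of \cite[\S2]{ACC}. Put $K_0=\GL_n(\mO_{F,p})$. Let $I\subset K_0$ be the upper triangular Iwahori subgroup and $N_0\subset I$ the upper triangular unipotent subgroup. Let $\mc T=\prod_{v\mid p}\mc T^n_{F_v}$, and let $\mc W$ be the space of characters of $(\mO_{F,p}^\times)^n$.

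For $\kappa\in\mc W$ and $r\gg0$, let $\mc A_\kappa^r$ be the $r$-analytic induction of $\kappa$ to $I$, as in \cite[\S2.2]{Han}. It consists of the functions on $N_0$ which are analytic on cosets modulo $p^r$. The element $z=\diag(p^{n-1},\dots,p,1)$ acts on it, up to a unit, by $f(x)\mapsto f(zxz^{-1})$. The operator $U=[IzI]$ is compact on chains. The finite slope part of $H_*(X_{K^pI},\mc A^r_\kappa)$ is independent of $r$ and is dual to finite slope overconvergent cohomology. Its systems of eigenvalues are the points of weight $\kappa$ on the eigenvariety. (Our $X_K$ is a torus bundle over the space used in \cite{Han}, which does not affect the set of eigensystems.)

We record the weight, and the eigenvalues $u_{v,i}$ of the normalized operators $U_{v,i}$, by the point $\delta\in\mc T$ with
\[
\kappa_{v,i}=\delta_{v,i}\,\eps^{i-1}|_{\mO_{F_v}^\times},\qquad u_{v,i}=\prod_{j\le i}(\delta_{v,j}\,\eps^{j-1})(\varpi_v).
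\]
A dominant weight $\lambda$ corresponds to $\kappa_{v,i}=\prod_\tau\tau^{-\lambda_{\tau,n+1-i}}$, and then $\mc V_\lambda^\vee\subset\mc A^0_\kappa$. With this normalization, a classical eigenvector whose Hecke polynomial at $v$ has ordered roots $\varphi_1,\dots,\varphi_n$ has $\delta_{v,j}=\operatorname{unr}(\varphi_j)x^{-h_j}$, where $h_{\tau,j}=\lambda_{\tau,n+1-j}+j-1$. The eigenvalue of $U$ has valuation
\[
\slope(\delta)=\sum_{v\mid p}[F_v:\Q_p]\sum_{0<k<n}\mu_k(\delta_v).
\]
We say that $(\rho,\delta)$ is \textit{overconvergent} if, for some $K^p$, there is an eigensystem with invariant $\delta$ whose Hecke polynomials are the characteristic polynomials of Frobenius under $\rho$.

\subsection{The lifting theorem}

Let $p>n$. Let $\rho:\Gal_F\to\GL_n(\mO)$ be continuous, and let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\mathbb A_F)$ of weight $0$. Let $S=S_p\sqcup R\sqcup S_a$ be a finite set of places, with each part stable under complex conjugation. We make the following assumptions, which are those of \cite[\S6.5]{ACC} adapted to \cite{Hev}.
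\begin{enumerate}[label=(H\arabic*)]
\item $\ol\rho=\ol{r_\iota(\pi)}$, and it satisfies condition (i) of Theorem \ref{thm:main}.
\item Every prime which lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$. For each $p$-adic place $\ol v$ of $F^+$ there is a second one, $\ol v'$, such that the local degrees of the remaining $p$-adic places add up to at least $\frac12[F^+:\Q]$.
\item $\ol\rho_v$ is trivial for $v\in S_p\cup R$. The representation $\rho$ is unramified outside $S_p\cup R$, and $\pi$ is unramified outside $R$. For $v\in R$ we have $q_v\equiv1\bmod p$, $\rho_v$ is unipotently ramified, and $\pi_v$ has an Iwahori-fixed vector.
\item $S_a$ contains places of two different residue characteristics. Each $v\in S_a$ is absolutely unramified, of odd residue characteristic, and satisfies $H^2(F_v,\operatorname{ad}\ol\rho)=0$.
\end{enumerate}

\begin{theorem}\label{thm:lifting}
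Assume (H1)--(H4). For each $v\mid p$ let $Z_v$ be an irreducible component of $X_\tri(\ol\rho_v)$ containing a point $(r'_v,\delta'_v)\in U_\tri(\ol\rho_v)$. Suppose that $r'_v$ is crystalline of weight $0$, that $r'_v\sim r_\iota(\pi)_v$, that $\delta'_{v,j}=\operatorname{unr}(\varphi_{v,j})x^{1-j}$ for some $\varphi_{v,j}$, and that $\slope(\delta')<1$.

Then $(\rho,\delta)$ is overconvergent for every $\delta\in\mc T$ such that $(\rho_v,\delta_v)\in Z_v$ for all $v\mid p$.
\end{theorem}

\subsection{Patching}

Let $K_v$ be the Iwahori subgroup for $v\in R$, the pro-$v$ Iwahori subgroup for $v\in S_a$, and $\GL_n(\mO_{F_v})$ for $v\notin S$. Let $R_0$ be the ring of deformations of $\ol\rho$ which are unramified outside $S$ and unipotently ramified at $R$. No condition is imposed at $p$. Put $\ell_0=n[F^+:\Q]-1$.

The Taylor--Wiles construction of \cite[\S\S6.2, 6.5]{ACC} provides sets of primes $Q_N$, a power series ring $S_\infty$ over $\mO$ with augmentation ideal $\mf a$, and quotients $S_N$ of $S_\infty$ by ideals tending to $0$. It also provides framed deformation rings $R_N$, which are $S_N$-algebras with $R_N/\mf a=R_0$, and surjections $R_\infty\to R_N$. Here $R_\infty$ is a power series ring over the completed tensor product of the local lifting rings at $S$. For a dominant weight $\lambda$, let $R_\infty^\lambda$ be the quotient of $R_\infty$ which is crystalline of weight $\lambda$ at $p$. The ring $R^0_\infty$ is equidimensional of dimension $\dim S_\infty-\ell_0$.

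Let $P_N$ be a minimal complex of finite projective $S_N[[K_0]]$-modules computing the framed completed homology at Taylor--Wiles level $Q_N$, localized as usual. Let $P_0$ be the analogous complex of $\mO[[K_0]]$-modules at level $K^p$. Then $P_N/\mf a\simeq P_0$, compatibly with Hecke operators; see \cite[Lemma 6.5.9]{ACC} and \cite[\S3]{GN}. The big Hecke algebra $\T_N$ acts on $P_N$ up to homotopy. By \cite{Sch} and \cite[Theorem 3.1.1]{ACC} there is an $S_N$-algebra map $R_N\to\T_N/J_N$, where $J_N$ is nilpotent of degree bounded independently of $N$.

At $p$ we use Hevesi's theorem \cite[Theorem 1.4]{Hev}, which applies by (H1) and (H2). It concerns the localized Hecke algebra acting on cohomology of level $K_0$ at $p$ with coefficients in $\mc V_\lambda$, modulo an ideal whose nilpotence degree is bounded in terms of $n$ and $[F:\Q]$. It says that the local representation at $v\mid p$ is given by a map from the crystalline lifting ring of weight $\lambda$. This map matches the coefficients of the characteristic polynomial of Frobenius with those of the Hecke polynomial at $v$, after both are scaled by a power of $p$ which does not depend on the tame level.

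Write $R_\infty$ as a quotient of $\mO[[X]]=\mO[[X_1,\dots,X_m]]$. Choose lifts $\theta_{i,N}\in\T_N$ of the images of the $X_i$, and lifts $g_N:S_\infty\to\mO[[X]]$ of the maps $S_\infty\to R_N$.

Since $P_N/\mf a\simeq P_0$, the terms of all the $P_N$ are base changes of a single graded projective $S_\infty[[K_0]]$-module. The differentials, and chain maps representing the $\theta_{i,N}$, are then matrices of bounded size over profinite rings. For $J=I$ or $K_0$, a double coset operator $[JgJ]$ is represented by a matrix with entries in the profinite module $S_N[[JgJ]]$, which does not depend on the coefficient module \cite[\S2.1]{Han}. The homotopies expressing relations between these operators are matrices of the same kind. Fix a non-principal ultrafilter, lift all entries to $S_\infty$, and take limits. We obtain:
\begin{itemize}[itemsep=0pt]
\item a complex $P_\infty$ of finite projective $S_\infty[[K_0]]$-modules with $P_\infty/\mf a\simeq P_0$;
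\item operators $\theta_1,\dots,\theta_m$ and Hecke operators at $p$, satisfying up to homotopy the relations which hold for every $N$;
\item maps $g:S_\infty\to\mO[[X]]$ and $R_\infty\twoheadrightarrow R_0$, whose composite kills $\mf a$.
\end{itemize}

For $J=I$ or $K_0$, put $H_*(\lambda,J)=H_*(\mc V_\lambda^\vee\otimes_{\mO[[J]]}P_\infty)$. This is a finite $S_\infty$-module, and $S_\infty[[X]]$ acts on it with $X_i$ acting by $\theta_i$. After inverting $p$, the Iwahori--Hecke algebra acts on $H_*(\lambda,I)$, and $H_*(\lambda,K_0)$ is the image of the spherical idempotent. We view $\Spec R_\infty$ as a closed subscheme of $\Spec S_\infty[[X]]$ through the graph of $g$.

\begin{lemma}\label{lem:support}
The support of $H_*(\lambda,K_0)$ lies in $\Spec R^\lambda_\infty$. At a closed point of the generic fibre, the Hecke polynomial at $v\mid p$ specializes to the characteristic polynomial of crystalline Frobenius.
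\end{lemma}

\begin{proof}
Let $f$ be an element of the ideal of $\Spec R_\infty^\lambda$, or the difference of two corresponding scaled coefficients of the two polynomials. By the results quoted above, a fixed power of the analogous element at level $N$ is null-homotopic on $\mc V^\vee_\lambda\otimes P_N$. Modulo an open ideal of $S_\infty$ these complexes have bounded cardinality. So the $\theta_{i,N}$ are nilpotent of bounded degree there, and $f$ may be replaced by a polynomial. The relation therefore passes to the limit.
\end{proof}

\subsection{An Euler characteristic}

For a minimal prime $\mf p$ of $R_\infty^0$, put
\[
\chi(\mf p)=\sum_i(-1)^i\length H_i(0,K_0)_{\mf p}.
\]
The minimal primes are indexed as $\mf p_{C,D}$, where $C$ is a choice of a component of the weight $0$ crystalline ring at each $v\mid p$, and $D$ is a choice of a component of the unipotent ring at each $v\in R$. Let $C_\pi$ be the unique choice containing $r_\iota(\pi)$. The following is the argument of \cite[\S6.3]{ACC} and \cite[\S3.2]{BCGNT}. We repeat it because we need the Euler characteristic and not only the support.

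\begin{proposition}\label{prop:euler}
$\chi(\mf p_{C_\pi,D})\ne0$ for every $D$.
\end{proposition}

\begin{proof}
Let $P=\mO\otimes_{\mO[[K_0]]}P_\infty$. The rational homology of $P/\mf a$ lies in an interval of length $\ell_0$ \cite[Theorem 2.4.10]{ACC}. By Lemma \ref{lem:support}, the support of $P$ in $\Spec S_\infty$ has codimension at least $\ell_0$. By \cite[Lemma 6.2]{CG}, the homology of $P_{\mf a}$ is then concentrated in one degree and is Cohen--Macaulay of codimension $\ell_0$. Its support contains the point of $\pi$. Hence $\chi(\mf p_{C_\pi,D})\neq0$ for some $D$.

We now apply Taylor's Ihara avoidance. At each $v\in R$ choose $n$ distinct characters of $k(v)^\times$ of order dividing $p$. Patch the weight $0$ complexes twisted by these characters, using the same sets $Q_N$ and the same ultrafilter, as in \cite[\S6.4]{ACC}. This gives a complex $P'$ supported on a ring $R'_\infty$, with compatible identifications $P/\varpi=P'/\varpi$ and $R^0_\infty/\varpi=R'_\infty/\varpi$. The twisted local rings at $R$ have irreducible spectra \cite[Proposition 3.1]{Tay}, so the minimal primes of $R'_\infty$ are indexed as $\mf p'_C$.

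Every generic point of the special fibre lies on a unique component of $\Spec R_\infty^0$, and on a unique component of $\Spec R'_\infty$. At $R$ this follows from \cite[Proposition 3.1]{Tay}. At $p$ it follows from \cite[Theorem 2.5.5]{BCGNT}, which says that for $p>n$ the weight $0$ crystalline lifting rings have generically reduced special fibres. The property passes to completed tensor products by \cite[Lemma 3.3]{BLGHT}.

Let $\mf q$ be a generic point of the special fibre on the component $(C_\pi,D)$. The Herbrand quotient formula \cite[Lemma 6.3.7]{ACC} shows that $\sum_i(-1)^i\length H_i(P/\varpi)_{\mf q}$ is a positive multiple of $\chi(\mf p_{C_\pi,D})$. For the same reason it is a positive multiple of the Euler characteristic of $P'$ at $\mf p'_{C_\pi}$. So the vanishing of $\chi(\mf p_{C_\pi,D})$ does not depend on $D$.
\end{proof}

\subsection{The patched eigenvariety}

Let $\mf S$ and $\mf X_\infty$ be the rigid generic fibres of $S_\infty$ and $R_\infty$, and put $\mf A=\mf S\times\mathbb A^m$. The graph of $g$ embeds $\mf X_\infty$ as a closed subspace of the open subset $\{|X_i|<1\}$ of $\mf A$. For $x\in\mf X_\infty$, let $r_{x,v}$ be the associated local representation.

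For affinoid opens $\mf S'\subset\mf S$ and $\Omega\subset\mc W$, form the complex
\[
\big(\mO(\mf S')\hot\mc A^r_\Omega\big)\otimes_{S_\infty[[I]]}P_\infty .
\]
Its terms are direct summands of orthonormalizable Banach modules. The actions of $S_\infty$ and $I$ on the coefficients are continuous for the operator norm. So the limit matrices act on this complex, and $U$ is compact and improves the radius of analyticity. The operators $\theta_i$ and $U_{v,i}$ commute up to homotopy.

These are the only properties used in the construction of \cite[\S\S3--4]{Han}. It yields a graded coherent sheaf $\mc M_*$ on $\mf A\times\mc T$, the finite slope homology. We denote its support by $\mc E_\infty$. This is a closed analytic subset. By the Tor spectral sequence \cite[Theorem 3.3.1]{Han}, its points are the finite slope systems of eigenvalues in the homology of the fibres of the complex over $\mf S\times\mc W$. The normalized operators $U_{v,i}$ have norm at most $1$, so all $\mu_k(\delta_v)\geq0$ on $\mc E_\infty$.

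Let $\mc N\subset\mc T$ be the open subset where $\delta$ is regular and $\slope(\delta)<1$. Put
\[
\mf X_\tri=\{(x,\delta)\in\mf X_\infty\times\mc T:\ (r_{x,v},\delta_v)\in X_\tri(\ol\rho_v)\text{ for all }v\mid p\},
\]
with its reduced structure.

\begin{lemma}\label{lem:classical}
Let $\lambda$ be a dominant weight and $\kappa\in\mc W$ the corresponding character.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item In slopes less than $1$, the homology of the above complex specialized at $\kappa$ is the sheaf attached to $H_*(\lambda,I)$.
\item Let $x\in\mf A$, and let $\delta\in\mc N$ have weight $\kappa$ and all $\mu_k(\delta_v)\ge0$. Then the completed stalk of $H_*(\lambda,I)$ at $(x,\delta)$ is isomorphic to the completed stalk of $H_*(\lambda,K_0)$ at $x$ and the spherical eigensystem determined by $\delta$.
\item Every point $(x,\delta)\in\mc E_\infty$ of weight $\kappa$ with $\delta\in\mc N$ lies in $\mf X_\tri$.
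\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $z$ maps $\mc A^r_\kappa$ into $\mc A^{r-1}_\kappa$, so $U$ is nilpotent on chains with coefficients in $\mc A^r_\kappa/\mc A^0_\kappa$. If $f$ lies in the unit ball of $\mc A^0_\kappa$, then $f(zxz^{-1})\equiv f(1)\bmod p$. The constants lie in $\mc V_\lambda^\vee[1/p]$, and $I$ preserves the unit ball. So $U$ has norm at most $1/p$ on chains with coefficients in $\mc A^0_\kappa/\mc V_\lambda^\vee[1/p]$. Neither quotient contributes in slopes less than $1$.

(2) Write $\delta_{v,j}=\operatorname{unr}(\varphi_j)x^{-h_j}$ and let $i<j$. Regularity gives $\varphi_j/\varphi_i\ne1,q_v$. The bound on the slopes gives $v_p(\varphi_i/\varphi_j)<v_p(q_v)$. So the associated unramified principal series is irreducible, with distinct exponents. On its Iwahori invariants, each eigenspace for the $U_{v,i}$ is a line, which the spherical idempotent maps isomorphically onto the spherical line. Both functors are exact, so the same holds for generalized eigenspaces in every finite length Hecke module with this generalized central character. Now pass to the inverse limit.

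(3) By (1), (2) and Lemma \ref{lem:support}, $r_{x,v}$ is crystalline with weights $h$ and Frobenius eigenvalues $\varphi_j$. Since $\mu_k(\delta_v)<1/[F_v:\Q_p]$, we conclude by \eqref{eq:noncritical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $x_\rho\in\mf X_\infty$ be the point $R_\infty\to R_0\to\mO$ given by $\rho$. Choose components $D$ containing $\rho_v$ for $v\in R$. Let $\mc Z\subset\mf X_\tri$ be the irreducible component given by the $Z_v$ and $D$. Then $(x_\rho,\delta)\in\mc Z$. Put $e=\dim R^0_\infty[1/p]$ and $b=\dim\mc W=n[F:\Q]$. The dimension of $X_\tri(\ol\rho_v)$ exceeds that of the crystalline locus by $n[F_v:\Q_p]$, so $\dim\mc Z=e+b$. We claim that $\mc Z\subset\mc E_\infty$.

Choose $x\in\mf X_\infty$ with $r_{x,v}=r'_v$ for $v\mid p$, whose components at $R$ lie on $D$ and are smooth points of the reduced unipotent lifting spaces. Put $y=(x,\delta')$. Near $y$ the space $\mf X_\tri$ is smooth and equal to $\mc Z$. Near $x$ the reduced scheme underlying $\Spec R_\infty^0[1/p]$ is regular, with generic point $\mf p_{C_\pi,D}$.

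Let $\widehat\mO$ be the completed local ring of $\mf A\times\mc T$ at $y$, and let $w=(w_1,\dots,w_b)$ be local coordinates on $\mc W$ at the trivial weight. Let $M_i$ and $H_i$ be the completed stalks at $y$ of $\mc M_i$ and $H_i(0,I)$. By Lemma \ref{lem:classical}(1) there is a Koszul spectral sequence of $\widehat\mO$-modules
\[
H_j(w;M_i)\Longrightarrow H_{i+j}.
\]
Nakayama's lemma, applied in the lowest non-vanishing degree at each prime, shows that $\bigoplus_iM_i/wM_i$ and $\bigoplus_iH_i$ have the same support.

By Lemma \ref{lem:classical}(2) and Lemma \ref{lem:support}, $H_i$ is the completion of $H_i(0,K_0)[1/p]$ at $x$. So this support has dimension at most $e$. By Proposition \ref{prop:euler}, it has a minimal prime $\mf p$ of dimension $e$ such that
\[
0\ne\sum_i(-1)^i\length H_{i,\mf p}=\sum_i(-1)^i\sum_j(-1)^j\length H_j(w;M_{i,\mf p}).
\]
By Serre's theorem \cite[Chapter IV.A, Theorem 1]{Ser}, the inner sum vanishes unless $\dim M_{i,\mf p}=b$. Hence $\mc E_\infty$ has an irreducible component $\mc Y$ through $y$ of dimension $e+b$, whose fibre over $\mc W$ has dimension $e$ at $y$.

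Choose $e$ functions which form a system of parameters of this fibre at $y$. Together with the weight, they define a map to $\mc W\times\mathbb A^e$ which is quasi-finite at $y$. So they define a finite map from a small affinoid neighbourhood $\mc Y'\subset\mc Y$ of $y$ to a product of polydiscs $\Omega\times\mathbb B^e$. We may assume that $\mc Y'$ lies over $\mc N$ and inside $\{|X_i|<1\}$. For dimension reasons, every irreducible component of $\mc Y'$ maps onto $\Omega\times\mathbb B^e$. Dominant algebraic weights are Zariski dense in $\Omega$, so the points above them are Zariski dense in $\mc Y'$. By Lemma \ref{lem:classical}(3) we get $\mc Y'\subset\mf X_\tri$. Comparing dimensions, $\mc Y'$ contains a neighbourhood of $y$ in $\mc Z$. Since $\mc E_\infty$ is closed and $\mc Z$ is irreducible, the claim follows.

In particular $(x_\rho,\delta)\in\mc E_\infty$. This point lies over $\mf a$. So its eigenvalues occur in a finite-dimensional slope part of $H_*(\mc A^r_\kappa\otimes_{\mO[[I]]}P_0)$, where $\kappa$ is the weight of $\delta$. The algebra $\T_0$ acts continuously on this space, and $\theta_i$ acts through the limit in $\T_0$ of the $\theta_{i,N}$. Choose an eigenvector for $\T_0$ in the eigenspace of $(x_\rho,\delta)$. The resulting map $R_\infty\to R_0\to\T_0/J_0\to\Qpbar$ agrees with $x_\rho$ on the $X_i$, and so equals $x_\rho$. Hence the Galois representation attached to this eigenvector is $\rho$.
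\end{proof}

\section{Non-ordinary automorphic lifts}\label{s:seed}

The condition $\slope(\delta')<1$ in Theorem \ref{thm:lifting} becomes stronger under base change. We therefore need a single component containing points of arbitrarily small slope, all connected to a classical form. Throughout this section $p>n$. We call a crystalline representation of weight $0$ \textit{non-ordinary} if its Newton and Hodge polygons meet only at their endpoints.

\subsection{Points of small slope}

\begin{lemma}\label{lem:FL}
Let $K/\Q_p$ be unramified, and let $r_0:\Gal_K\to\GL_n(\mO)$ be crystalline of weight $0$ and non-ordinary. Then some irreducible component $Z_0$ of $X_\tri(\ol r_0)$ contains accessible pairs $(r',\delta')$ with $r'\sim r_0$, with $\delta'_j=\operatorname{unr}(\varphi_j)x^{1-j}$, and with all slopes arbitrarily small.
\end{lemma}

\begin{proof}
Let $f=[K:\Q_p]$ and $\Pi=\diag(1,p,\dots,p^{n-1})$. We use Fontaine--Laffaille theory with coefficients \cite[\S2.4.1]{CHT}. The representation $r_0$ is described by matrices $g_1,\dots,g_f\in\GL_n(\mO)$, with $\varphi^f$ conjugate to $g_1\Pi\cdots g_f\Pi$. Deforming the $g_i$ gives families of crystalline lifts of $\ol r_0$. All of these connect to $r_0$, because the lifting ring is formally smooth.

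Choose a diagonal matrix $\zeta\in\GL_n(\mO)$ such that no ratio of two of its entries is a root of unity. Consider the family $r_s$ over $\mO[[s]]$ given by the matrices $g_i+s\zeta$. We have
\[
\operatorname{tr}\textstyle\bigwedge^k\varphi^f=p^{fk(k-1)/2}c_k(s),\qquad c_k(s)\equiv\displaystyle\prod_i\Delta_k(g_i+s\zeta)\pmod p,
\]
where $\Delta_k$ is the leading principal minor of size $k$. The reduction of $c_k$ modulo $\varpi$ is a non-zero polynomial. Let $m_k$ be its order of vanishing at $s=0$. Then $m_0=m_n=0$, and $m_k>0$ for $0<k<n$ because $r_0$ is non-ordinary.

On a thin annulus $0<v_p(s)<\epsilon$ we have $v_p(c_k(s))=m_kv_p(s)$. There the eigenvalues $\varphi_1,\dots,\varphi_n$ of $\varphi^f$ have the distinct valuations $f(k-1)+(m_k-m_{k-1})v_p(s)$, so they are analytic in $s$. The parameter $\delta_s=(\operatorname{unr}(\varphi_j)x^{1-j})_j$ has slopes $m_kv_p(s)/f$. These are positive and tend to $0$ with $v_p(s)$, and $(r_s,\delta_s)$ is a pair by \eqref{eq:noncritical}.

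It is very regular unless some ratio $\varphi_i/\varphi_j$ with $i\neq j$ is a root of unity, or $p^f$ times a root of unity. For each root of unity this is a polynomial condition on $s$. It does not hold identically, because $s^{-f}\varphi^f$ tends to $(\zeta\Pi)^f$ as $s\to\infty$. So $(r_s,\delta_s)$ is accessible for all but countably many $s$ in the annulus. The annulus is irreducible, so it maps to a single component $Z_0$.
\end{proof}

\subsection{The Fermat fibre of the Dwork family}

\begin{proposition}\label{prop:dwork}
Let $\ol\rho$ satisfy condition (i) of Theorem \ref{thm:main}. There are a finite Galois CM extension $F_1/F$, linearly disjoint from any given finite extension and over which (i) still holds, and a regular algebraic cuspidal representation $\pi$ of $\GL_n(\mathbb A_{F_1})$ of weight $0$, such that:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $\ol{r_\iota(\pi)}\simeq\ol\rho|_{\Gal_{F_1}}$;
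\item for each $w\mid p$ there is a representation $r_{0,w}$ as in Lemma \ref{lem:FL} such that, over a finite extension of $F_{1,w}$, we have $r_\iota(\pi)_w\sim r_{0,w}$ and $\pi_w$ is unramified.
\end{enumerate}
\end{proposition}

\begin{proof}
We recall the proof of \cite[Theorems 1.1 and 1.4]{Qia}, where our $p$ is called $l$. It uses the Dwork family
\[
X_1^N+\dots+X_N^N=NtX_1\cdots X_N
\]
and the rank $n$ piece $V_t$ of its middle cohomology cut out by an explicit character $(a_1,\dots,a_N)\in(\Z/N)^N$. The non-zero $a_i$ are distinct. There are exactly $n$ classes $b_1,\dots,b_n$ with $a_i+b_j\ne0$ for all $i$. By the formulas in \cite[\S3]{Qia}, the classes $2b_j$ are represented by distinct non-zero integers $b'_j$ which do not depend on $N$.

The integer $N$ must be odd, larger than $100n+100$, and prime to a given finite set of primes. The order of $p$ modulo $N$ must be divisible by a given integer, and $-1$ must not be a power of $p$ modulo $N$. Qian chooses an auxiliary prime $l'$ and constructs a geometrically connected variety $T/\Q$, the Weil restriction of a finite \'etale cover of the base of the family. Its points identify $V_t$ modulo $p$ with a twist of $\ol\rho$, and $V_t$ modulo $l'$ with a twist of a symmetric power of the $l'$-torsion of an elliptic curve. He finds a point by Moret-Bailly's theorem, with local conditions at $\infty$, $l'$ and $p$. The automorphy of $V_t$ follows from a lifting theorem at $l'$. The condition at $p$ is used only to make $V_t$ ordinary at $p$.

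We make two changes. First, if $N_0$ satisfies the conditions on $N$ then so does every power of $N_0$, and we take $N=N_0^m$ with $m$ large. We claim that $V_0$ is then non-ordinary, up to twist, at every place of $\Q(\zeta_N)$ above $p$.

The Fermat fibre $V_0$ is a sum of $n$ crystalline characters, indexed by the $b_j$. The embeddings of $\Q(\zeta_N)$ are indexed by $c\in(\Z/N)^\times$, and those inducing a given $p$-adic place form a coset of $\langle p\rangle$. Let $[\,\cdot\,]$ denote the least non-negative residue modulo $N$. By \cite[\S7]{Del}, the weight of the $j$-th character at $c$ is $W([cb_j])$, where
\[
W(x)=\frac1N\sum_i[ca_i+x]-1 .
\]
For $0<x<N$, the difference $W(x)-W(x-1)$ is $1$ if $x$ is one of the $[cb_j]$, and $0$ otherwise. So the weights at $c$ are consecutive integers, in the same order as the $[cb_j]$.

The closure of $\langle p\rangle$ in $\prod_{\ell\mid N_0}\Z_\ell^\times$ is open. Hence every coset of $\langle p\rangle$ contains classes $2y_+$ and $2y_-$, with integers $y_-<0<y_+$ bounded independently of $m$. For large $m$, the residues $[y_+b'_j]$ and $[y_-b'_j]$ are in opposite orders. So no proper non-empty set of the $n$ characters carries the lowest weights at every embedding in the coset. The Frobenius slope of a crystalline character is the average of its weights, so the Newton polygon lies strictly above the Hodge polygon away from the endpoints. This proves the claim. Let $r_{0,w}$ be the twist of $V_0$ to weight $0$ by a crystalline character of the unramified field $\Q(\zeta_N)_w$.

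Second, we change the local condition at $p$. Choose a finite Galois extension $L_p/\Q_p$ such that $T(L_p)$ has a point all of whose $t$-coordinates vanish. Over a fixed $p$-adic field, $V_t$ is crystalline for $t$ near $0$, and its reduction modulo any given power of $p$ is locally constant in $t$. The components of the crystalline lifting ring partition its compact set of $\mO$-points into finitely many closed sets. Hence $V_t\sim V_0$ for $t$ near $0$. We impose this open condition at $p$, using Moret-Bailly's theorem in the form \cite[Proposition 3.1.1]{BLGGT}, which allows the completion $L_p$ to be prescribed.

The rest of Qian's proof is unchanged. It gives $F_1$ and a point $t\in F_1$ for which $V_t$ is automorphic. The weights of $V_t$ are consecutive at each embedding. By Clozel's purity lemma, a twist by an algebraic Hecke character has weight $0$, and a further twist of finite order gives (1). Over a finite extension of $F_{1,w}$, the representation $r_\iota(\pi)_w$ connects to an unramified twist of $r_{0,w}$, and hence to $r_{0,w}$ itself. By \cite[Theorem 1.1]{Hev}, the semisimplified parameter of $\pi_w$ is that of $r_\iota(\pi)_w$. The Dwork fibre has good reduction at $w$, so its Frobenius eigenvalues are Weil numbers of a single weight. Thus the parameter of $\pi_w$ has no monodromy, and (2) follows.
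\end{proof}

\section{Trianguline Galois representations}\label{s:main}

We can now combine the three steps.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $v\mid p$, let $Z_v$ be a component containing $(\rho_v,\delta_v)$ and an accessible pair. Take $F_1$, $\pi$ and $r_{0,w}$ from Proposition \ref{prop:dwork}, and let $Z_{0,w}$ be the component given by Lemma \ref{lem:FL}. Both $Z_v$ and $Z_{0,w}$ contain accessible pairs. By Theorem \ref{thm:local}, for each $w\mid v$ there is a finite extension $K_w/F_{1,w}$, over which both residual representations are trivial, such that
\[
(Z_v)_{K_w}=(Z_{0,w})_{K_w}.
\]
Enlarging $K_w$, we may assume that Proposition \ref{prop:dwork}(2) holds over $K_w$. These properties persist over all further finite extensions.

We now make the usual solvable base change \cite[\S6.5.12]{ACC}. Let $F'$ be the compositum of $F_1$ with a solvable Galois CM extension of $\Q$, chosen by \cite[Lemma 4.1.2]{CHT}. We take it to be linearly disjoint from the given field and from the Galois closure of the field cut out by $\ol\rho$ and $\zeta_p$, so that condition (i) is preserved. We require the completions of $F'$ above $w$ to contain $K_w$. At the places where $\rho$ or $\pi$ ramifies, we take the completions large enough for (H3) to hold. For (H2), we adjoin suitable imaginary quadratic fields, and a totally real field of degree at least $4$ in which $p$ splits completely. Chebotarev's theorem, applied to the element $\sigma$ of (i), gives a set $S_a$ as in (H4). The base change of $\pi$ to $F'$ is cuspidal because $\ol\rho$ remains irreducible.

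The field $F'$ is now fixed. By Lemma \ref{lem:FL} we can choose accessible pairs $(r'_w,\delta'_w)\in Z_{0,w}$, with $r'_w\sim r_{0,w}$, whose slopes are so small that their restrictions to the completions of $F'$ satisfy $\slope(\delta')<1$. These restrictions are regular, they connect to $r_\iota(\pi)$, and they lie on the same components as the restrictions of $(\rho_v,\delta_v)$. Theorem \ref{thm:lifting} shows that $(\rho|_{\Gal_{F'}},\delta\circ\Nm_{F'/F})$ is overconvergent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Condition (i) holds for $\operatorname{Sym}^m\ol\rho$ by \cite[Lemma 7.1.6]{ACC}. Let $(\delta_1,\delta_2)$ be a parameter of $\rho_v$. Then $\mu(\delta_1)>0$, because $\rho_v$ is irreducible. The representation $\operatorname{Sym}^m\rho_v$ is trianguline of parameter $(\delta_1^{m-j}\delta_2^j)_{0\le j\le m}$, with slopes $k(m+1-k)\mu(\delta_1)>0$ and weights in $\Z_p$. Every ratio of two of these characters has an irrational weight, so the parameter is very regular. Now apply Theorem \ref{thm:main}.
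\end{proof}

\subsection{Towards the full conjecture}\label{ss:final}

We end by recording where the main restrictions enter.

The condition on weights is used only in Step 1 of the proof of Theorem \ref{thm:local}, to reach a de Rham point. It could be dropped if every non-ordinary component of $X_\tri$ were shown to contain a very regular pair with weights in $\Z_p$. A similar restriction, to components containing a crystalline point, appears in the conjecture of \cite{BHS}.

Theorem \ref{thm:lifting} allows some of the slopes to vanish. To treat such triangulations one would need a version of Theorem \ref{thm:local} for each set of vanishing slopes. One would also need a classical form whose Newton and Hodge polygons touch at exactly those indices, and Proposition \ref{prop:dwork} does not provide one.

The base change seems harder to remove. Theorem \ref{thm:local} gives no information about the components over a fixed field, and classical descent does not apply to points which are not classical. Over a fixed field, our method yields the components described in Theorem \ref{thm:lifting}.

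\begin{thebibliography}{BCGNT}

\bibitem[ACC+]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem[AHTW]{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

\bibitem[BCGNT]{BCGNT} G.~Boxer, F.~Calegari, T.~Gee, J.~Newton, J.~Thorne, \emph{The Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, arXiv:2309.15880.

\bibitem[Bel]{Bel} R.~Bellovin, \emph{Modularity of trianguline Galois representations}, arXiv:2108.02823.

\bibitem[Ber]{Ber} L.~Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).

\bibitem[BHS]{BHS} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

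\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem[BLGHT]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).

\bibitem[BLL]{BLL} R.~Bartlett, B.~Le~Hung, B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, arXiv:2604.17466.

\bibitem[CG]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[CM]{CM} F.~Calegari, B.~Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu 8 (2009).

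\bibitem[CN]{CN} A.~Caraiani, J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem[Col]{Col} P.~Colmez, \emph{Une construction de $B_{\mathrm{dR}}^+$}, Rend. Semin. Mat. Univ. Padova 128 (2012).

\bibitem[Del]{Del} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[Eme]{Eme} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.

\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FKMM]{FKMM} M.~Finkelberg, A.~Kuznetsov, N.~Markarian, I.~Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. 201 (1999).

\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare, S.~Patrikis, \emph{Trianguline lifts of global mod $p$ Galois representations}, arXiv:2202.00405.

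\bibitem[Gee]{Gee} T.~Gee, \emph{A modularity lifting theorem for weight two Hilbert modular forms}, Math. Res. Lett. 13 (2006).

\bibitem[GN]{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[Han]{Han} D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, with an appendix by J.~Newton, J. Reine Angew. Math. 730 (2017).

\bibitem[Hev]{Hev} B.~Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.

\bibitem[HT]{HT} D.~Hansen, J.~Thorne, \emph{On the $\GL_n$-eigenvariety and a conjecture of Venkatesh}, Selecta Math. 23 (2017).

\bibitem[Iva]{Iva} J.~Ivan\v{c}i\'c, \emph{Local-global compatibility with $p$-adic Langlands program for completed (co)homology of $\GL_2$ over CM fields}, arXiv:2611.24802.

\bibitem[Kis03]{Kis03} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).

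\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[McD]{McD} V.~McDonald, \emph{Eigenvarieties over CM fields and trianguline representations}, arXiv:2504.18319.

\bibitem[Qia]{Qia} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. 231 (2023); arXiv:2104.09761.

\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Local Algebra}, Springer, 2000.

\bibitem[Tay]{Tay} R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II}, Publ. Math. IH\'ES 108 (2008).

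\end{thebibliography}

\end{document}
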